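\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\E}{\boldsymbol{E}}
\newcommand{\Prob}{\boldsymbol{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Solutions of random polynomial systems]{Solutions of random polynomial
systems: large deviation estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Kostlan polynomials, critical points, Kac--Rice formula, large
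deviations, hole probability}

\begin{abstract}
Let $N_d$ be the number of real solutions of $n$ independent Kostlan equations
of degree $d$ in $n$ unknowns, or the number of critical points of one Kostlan
polynomial. For every $n$ we prove that $d^{-n/2}N_d$ satisfies a large
deviation principle with speed $d^{n/2}$, whose rate function is convex and has
a single zero. We also show that $-\log\Prob(N_d\geq t)$ is of order
$t^{1+2/n}/d$ throughout the range $Cd^{n/2}\leq t\leq cd^n$. It follows that
maximal real hypersurfaces have probability at most $e^{-cd^{n+1}}$. For the
complex solutions we obtain deviation and hole estimates with the optimal speed
$d^{n+1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setup}
Fix $n\geq1$. Let $\bK$ be $\bR$ or $\bC$, and set $\beta:=\dim_\bR\bK$. We write
$H_d$ for the space of forms of degree $d$ on $\bK^{n+1}$, equipped with the
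Bombieri inner product: the monomials are orthogonal, and
$\|x^\alpha\|^2=\alpha!/d!$. A \emph{Kostlan polynomial} is a standard Gaussian
vector $f\in H_d$. Its covariance kernel is
\[
\E\bigl(f(p)\overline{f(q)}\bigr)=\lan p,q\ran^d.
\]
We consider three random finite subsets of the projective space
$\bP=\bK\bP^n$.
\begin{itemize}
\item[(a)] $\bK=\bR$, and the set consists of the solutions of $F=0$, where
$F=(f_1,\dots,f_n)$ has independent Kostlan components.
\item[(b)] $\bK=\bR$, $F=f$ is a single Kostlan polynomial, and the set consists
of the antipodal pairs of critical points of $f|_{S^n}$.
\item[(c)] The same as (a), with $\bK=\bC$.
\end{itemize}
In each model we call the points of the set \emph{zeros}, and we denote their
number by $N_d$. In model (a), Shub and Smale \cite{SS} showed that
$\E N_d=d^{n/2}$. In model (c) we have $N_d=d^n$ almost surely, and the zeros
become uniformly distributed as $d\to\infty$. The question addressed here is how
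unlikely it is that these laws fail.

The letters $c,C$ denote positive constants that depend only on $n$, unless a
subscript indicates otherwise. We always assume that $d\geq C$.

\subsection{The main results}

\begin{theorem}\label{th: ldp}
In each of the models {\rm(a)}, {\rm(b)} there is a convex function
$I:\bR\to[0,\infty]$ with compact sublevel sets such that, for every Borel set
$A\subset\bR$, all the limit points as $d\to\infty$ of
\[
d^{-n/2}\log\Prob\bigl(d^{-n/2}N_d\in A\bigr)
\]
lie between $-\inf_{A^\circ}I$ and $-\inf_{\overline A}I$. The function $I$
vanishes at exactly one point, namely $\nu=\lim d^{-n/2}\E N_d$. In particular,
for every $\delta>0$ and all sufficiently large $d$,
\[
\Prob\bigl(|N_d-\E N_d|>\delta d^{n/2}\bigr)\leq\exp\bigl(-c_\delta d^{n/2}\bigr).
\]
\end{theorem}

We do not compute $I$. The next theorem determines its order of growth, and it
follows the upper tail up to the scale of the B\'ezout number.

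\begin{theorem}\label{th: tail}
In the models {\rm(a)}, {\rm(b)} we have
\begin{align}
\Prob(N_d\geq t)&\leq\exp\bigl(-c\,t^{1+2/n}/d\bigr),&& t\geq Cd^{n/2},\label{eq: up}\\
\Prob(N_d\geq t)&\geq\exp\bigl(-C\,t^{1+2/n}/d\bigr),&& d^{n/2}\leq t\leq cd^n.\label{eq: low}
\end{align}
Consequently $cx^{1+2/n}\leq I(x)\leq Cx^{1+2/n}$ for $x\geq C$.
\end{theorem}

\begin{corollary}\label{cor: betti}
Let $b(f)$ be the sum of the $\bZ/2$-Betti numbers of the real Kostlan
hypersurface $\{f=0\}\subset\bR\bP^n$. Then \eqref{eq: up} holds with $b(f)$ in
place of $N_d$. In particular, the probability that the hypersurface is maximal
in the sense of the Smith--Thom inequality is at most $\exp(-cd^{n+1})$.
\end{corollary}

\begin{proof}
By Morse theory, the total Betti numbers of $\{f\geq0\}$ and $\{f\leq0\}$ in
$S^n$ add up to at most $2N_d$, with $N_d$ as in model (b). The Mayer--Vietoris
sequence bounds the total Betti number of their intersection by $2N_d+2$. The
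Gysin sequence of the double cover then gives $b(f)\leq n(2N_d+2)$. Finally, a
maximal hypersurface has $b(f)\geq cd^n$.
\end{proof}

Let $\omega$ be the Fubini--Study form of $\bC\bP^n$, normalized by
$\int\omega^n=1$. In model (c) set
$Z_F(\varphi):=d^{-n}\sum_{F(y)=0}\varphi(y)$.

\begin{theorem}\label{th: complex}
If $\varphi:\bC\bP^n\to\bR$ satisfies $\|\varphi\|_{C^2}\leq1$, and
$Cd^{-1}\log d\leq\delta\leq1$, then
\begin{equation}\label{eq: complex}
\Prob\Bigl(\Bigl|Z_F(\varphi)-\int\varphi\,\omega^n\Bigr|>\delta\Bigr)
\leq C\exp\bigl(-c\,\delta^2d^{n+1}\bigr).
\end{equation}
If $U$ is a nonempty open set whose closure misses some hyperplane, then for
large $d$ the probability that $U$ contains no zero lies between
$\exp(-C_Ud^{n+1})$ and $\exp(-c_Ud^{n+1})$.
\end{theorem}

\subsection{Outline of the proofs}
Our starting point is the mechanism behind Nicolaescu's variance estimate for
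the critical points of random Fourier series \cite{N}. The two-point Kac--Rice
density is a quotient. Its denominator is the square root of a covariance
determinant, and it vanishes when the two points collide. Its numerator is an
expected product of Jacobians, and it vanishes there too. The explanation
offered in \cite{N} is the mean value theorem: the derivative of a map, averaged
over the segment joining two zeros, has a kernel. We need this compensation for
an arbitrary number of points, with a loss that is only exponential in that
number.

\medskip\noindent{\bf Step 1. The mean value identity.}
The determinant of the averaged derivative based at a zero $y$ is a polynomial
that vanishes at all the other zeros. Its value at $y$ is the Jacobian. Hence
zeros with Jacobian of size $e^{-s}$ have a covariance determinant of size at
least $e^{-Cs}$ per point, for the Kostlan field of degree $8nd$.

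\medskip\noindent{\bf Step 2. Extracting a root.}
This does not suffice, since the degree is too high and the factor $e^{-s}$
cannot pay for $e^{Cs}$. We prove an inequality for the effective ranks of
entrywise powers of the covariance matrix. It allows us to divide both the
degree and the exponent $Cs$ by any fixed integer, at the price of keeping only
a fixed proportion of the zeros.

\medskip\noindent{\bf Step 3. Exponential moments.}
On the retained zeros the numerator of the Kac--Rice density dominates. Each zero
with Jacobian below $e^{-s}$ therefore costs a factor $e^{-cs}$ in probability,
however the zeros are clustered.

\medskip\noindent{\bf Step 4. Stability.}
The other zeros survive small perturbations. We count them by comparing $F$ with
a family of independent fields in the real case, and with a random perturbation
of $F$ in the complex case.

\subsection{Related results}
For model (a), the variance asymptotics and the central limit theorem are due to
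Armentano, Aza\"is, Dalmao and Le\'on \cite{AADL}. Gass and Stecconi \cite{GS}
and Ancona and Letendre \cite{AL} desingularized the Kac--Rice densities of any
fixed order. The four authors then obtained the asymptotics of all the cumulants
for zeros and critical points of Gaussian fields \cite{AGLS}. This gives
concentration faster than any power of the volume. We know of no earlier
concentration estimate at volume speed for (a) or (b) when $n\geq2$.

In one variable, Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} proved
exponential concentration for the zeros of analytic stationary processes by
means of Jensen's formula; see \cite{NZ,ANW} for random polynomials. The large
deviation form of the distribution of the number of real roots was predicted by
Schehr and Majumdar \cite{SM}. Regions free of critical points are the subject
of the recent preprint \cite{Holes}.

Gayet and Welschinger \cite{GW} discovered that maximal real curves are
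exponentially rare. Diatta and Lerario \cite{DL}, Breiding, Keneshlou and
Lerario \cite{BKL} and Ancona \cite{A} extended this phenomenon by approximating
the polynomial with one of lower degree. That method yields an exponent of order
$t^{2/n}/d$ in \eqref{eq: up}, so of order $d$ for maximal hypersurfaces. Our
exponent is larger by the factor $t$.

For the zeros of \emph{one} holomorphic section, Shiffman, Zelditch and Zrebiec
\cite{SZZ} obtained the speed $d^{n+1}$ on any polarized manifold, following
Sodin and Tsirelson \cite{ST}; see \cite{ZZ} for the full large deviation
principle on $\bC\bP^1$. For simultaneous zeros, the estimates known to us go
back to Dinh and Sibony \cite{DS} and have speed $d$. Theorem \ref{th: complex}
gives the correct speed for the points cut out in $\bC\bP^n$. We do not treat
other manifolds.

The separation into stable and unstable parts in Step 4 comes from Nazarov and
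Sodin \cite{NS}, as does the use of barriers for lower bounds. The determinant
in Step 1 is a classical B\'ezoutian. Taking powers of an extremal polynomial,
as we do in Step 2, is a familiar device in the study of Bergman kernels.

\subsection{Organization of the paper}
Section \ref{s: cov} recalls the Kac--Rice formula and carries out Steps 1 and
2, which are deterministic. Section \ref{s: irr} contains Step 3. The three
theorems are proved in Section \ref{s: proofs}. Appendix \ref{s: a} collects
some routine estimates for Kostlan polynomials.

\section{The covariance matrix of a set of zeros}\label{s: cov}

\subsection{The Kac--Rice formula}
We represent the points of $\bP$ by unit vectors, and we multiply the standard
distance on $\bP$ by $\sqrt d$. Balls, derivatives and volumes on $\bP$ and
$S^n$ refer to this rescaled metric, except for the norm of $\varphi$ in Theorem
\ref{th: complex}. The volume of $\bP$ is a constant multiple of
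\[
V:=d^{\beta n/2}.
\]
Set $\Phi:=F$ in the models (a), (c), and $\Phi:=\nabla(f|_{S^n})$ in model (b).
For a zero $y$ we write $J(y):=|\det_\bK\nabla\Phi(y)|$. The Gaussian vector
$\Phi(y)$ is nondegenerate at every point, so almost surely $J>0$ at all the
zeros.

Let $\mathcal T\subset\bP^M$ be a Borel set of $M$-tuples
$\mathbf y=(y_1,\dots,y_M)$ for which $(\Phi(y_i))_{i\leq M}$ is nondegenerate.
Denote by $p(\mathbf y)$ the density of this vector at the origin. By the
Kac--Rice formula \cite[Chap.~6]{AW}, the expected number of tuples in
$\mathcal T$ that consist of zeros with $J<\ve$ is
\begin{equation}\label{eq: KR}
\int_{\mathcal T}p(\mathbf y)\,
\E\Bigl(\prod_iJ(y_i)^\beta\mathbf 1_{J(y_i)<\ve}\Bigm|\Phi(y_i)=0\ \forall i\Bigr)
d\mathbf y\leq\bigl(CV\ve^\beta\bigr)^M\sup_{\mathcal T}p.
\end{equation}

\subsection{Regular zeros}
We use three standard properties of the Bombieri norm. If $h\in H_D$, $g$ is any
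form, $x$ is a vector and $B$ is a linear map, then
\begin{equation}\label{eq: bomb}
|h(x)|\leq\|h\|\,|x|^D,\qquad\|gh\|\leq\|g\|\,\|h\|,\qquad
\|h\circ B\|\leq\|B\|^D\|h\|.
\end{equation}
Given $y\in\bP$, choose orthonormal coordinates $x=(x_0,x')$ in which $y=(1,0)$.
We call them \emph{adapted} to $y$. Write $h=\sum_lh^{[l]}$, where $h^{[l]}$ has
degree $l$ in $x'$. Define the local norm
\[
|h|_y^2:=\sum_l4^{-l}\|h^{[l]}\|^2=\|h\circ B_y\|^2,\qquad
B_y(x_0,x'):=(x_0,x'/2).
\]
For a system $F$ we add the squared norms of the components. By
\eqref{eq: bomb},
\begin{equation}\label{eq: growth}
\bigl|F(1,z/\sqrt d)\bigr|\leq|F|_y\,e^{2|z|^2},\qquad z\in\bC^n.
\end{equation}
By Cauchy's estimates, $|F|_y$ thus controls any fixed number of derivatives of
$F$ on a ball of fixed radius around $y$.

Let $s\geq1$. A zero $y$ is called \emph{$s$-regular} if
\[
J(y)\geq e^{-s}\quad\text{and}\quad|F|_y\leq e^s.
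\]
A finite set $E\subset\bP$ is called \emph{$(D,\lambda)$-interpolating} if for
each $y\in E$ there is $h\in H_D$ such that
\[
h(y)=1,\qquad h=0\ \text{on}\ E\setminus\{y\},\qquad\|h\|^2\leq\lambda.
\]
This property passes to subsets. It is also preserved when $D$ increases, since
$h$ can be multiplied by a power of the adapted coordinate $x_0$.

\subsection{The mean value identity}

\begin{lemma}\label{lem: bez}
The set of $s$-regular zeros is $(8nd,\Lambda_s)$-interpolating, where
$\Lambda_s:=Ce^{2(n+1)s}$.
\end{lemma}

\begin{proof}
Fix an $s$-regular zero $y$ and coordinates adapted to it. For $1\leq i\leq n$
set $P_i:=f_i$ in the models (a), (c), and
\[
P_i:=d^{-1/2}\bigl(x_0\partial_if-x_i\partial_0f\bigr)
\]
in model (b). The forms $P_i\in H_d$ vanish at every zero, and
\[
J(y)=\bigl|\det\bigl(d^{-1/2}\partial_jP_i(y)\bigr)_{1\leq i,j\leq n}\bigr|.
\]
A computation on monomials shows that, for $h\in H_D$ and $j\geq1$,
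\begin{equation}\label{eq: mono}
\|\partial_jh^{[l]}\|^2\leq Dl\,\|h^{[l]}\|^2,\qquad
\|x_0^mh^{[l]}\|^2\leq\Bigl(\frac D{D+m}\Bigr)^l\|h^{[l]}\|^2.
\end{equation}
The operator $x_i\partial_0$ is the adjoint of $x_0\partial_i$. So in model (b)
we have $\|P_i^{[l]}\|\leq\sqrt{l+1}\,(\|f^{[l+1]}\|+\|f^{[l-1]}\|)$. In all
three models, therefore,
\begin{equation}\label{eq: P}
\sum_l8^{-l}\|P_i^{[l]}\|^2\leq C|F|_y^2.
\end{equation}
Since $P_i(y)=0$, we can write $P_i=\sum_{j=1}^na_{ij}x_j$, where
\[
a_{ij}(x):=\int_0^1\partial_jP_i(x_0,\tau x')\,d\tau
=\sum_{l\geq1}\frac1l\,\partial_jP_i^{[l]}(x).
\]
By \eqref{eq: mono} and \eqref{eq: P}, the forms $d^{-1/2}x_0^{7d}a_{ij}$ have
norm at most $C|F|_y$. Their determinant $\Delta$ has degree $n(8d-1)$, and
\[
|\Delta(y)|=J(y),\qquad\|\Delta\|\leq C|F|_y^n.
\]
At any other zero, the vector $x'$ is nonzero and lies in the kernel of
$(a_{ij})$, so $\Delta$ vanishes there. The form $\Delta/\Delta(y)$ has the
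required properties.
\end{proof}

\subsection{An inequality for effective ranks}
For a finite set $E\subset\bP$, consider the covariance matrix
$G_D=(\lan y,y'\ran^D)_{y,y'\in E}$ and its \emph{effective rank}
\[
r_D(\lambda):=\tr\bigl(\lambda G_D(1+\lambda G_D)^{-1}\bigr),\qquad\lambda>0.
\]
The matrix $G_D$ is the Gram matrix of the unit vectors
$e_y=\lan\cdot,y\ran^D\in H_D$, which satisfy $h(y)=\lan h,e_y\ran$. Thus $E$ is
$(D,\lambda)$-interpolating if and only if each $e_y$ has squared distance at
least $1/\lambda$ from the span of the others.

\begin{lemma}\label{lem: rank}
{\rm(i)} If $E$ is $(D,\lambda)$-interpolating, then $r_D(2\lambda)\geq|E|/2$.

\noindent{\rm(ii)} If $G_D=G'+G''$ with $G',G''\geq0$, then
$r_D(\lambda)\leq\rank G'+\lambda\tr G''$.

\noindent{\rm(iii)} For all $\lambda,\mu>0$, the set $E$ has a
$(D,\lambda)$-interpolating subset $S$ with $|S|\geq r_D(\mu)-\mu|E|/\lambda$.
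\end{lemma}

\begin{proof}
(i) The diagonal entries of $G_D^{-1}$ are at most $\lambda$. Hence
\[
|E|-r_D(2\lambda)=\tr(1+2\lambda G_D)^{-1}\leq(2\lambda)^{-1}\tr G_D^{-1}\leq|E|/2.
\]

(ii) Each of the $\rank G'$ largest eigenvalues of $G_D$ contributes at most $1$
to $r_D(\lambda)$. The sum of the other eigenvalues is at most the trace of the
compression of $G_D$ to $\ker G'$, which is at most $\tr G''$.

(iii) Choose $S\subset E$ that maximizes $\lambda^{|S|}\det(G_D|_{S\times S})$.
Removing a point does not increase this quantity, so $S$ is
$(D,\lambda)$-interpolating. Adding a point does not increase it either. So every
$e_y$, $y\in E$, has squared distance at most $1/\lambda$ from
$W=\operatorname{span}\{e_z:z\in S\}$. Now apply (ii) to the Gram matrices of
the projections of the $e_y$ on $W$ and on $W^\perp$.
\end{proof}

\begin{lemma}\label{lem: power}
For every finite set $E$, all integers $D,k\geq1$ and all $\lambda>0$,
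\[
r_{kD}(\lambda^k)\leq k^{n+1}r_D(\lambda).
\]
\end{lemma}

\begin{proof}
The matrices do not change if a real set $E$ is regarded as a subset of
$\bC\bP^n$, so we may assume that $\bK=\bC$. The operator
$T=\sum_{y\in E}\lan\cdot,e_y\ran e_y$ on $H_D$ has the same nonzero eigenvalues
as $G_D$. For a unit vector $z\in\bC^{n+1}$ set
\begin{align*}
\kappa_{D,\lambda}(z)&:=\max\Bigl\{|h(z)|^2:\ h\in H_D,\
\|h\|^2+\lambda\sum_{y\in E}|h(y)|^2\leq1\Bigr\}\\
&=\bigl\lan(1+\lambda T)^{-1}e_z,e_z\bigr\ran\in[0,1].
\end{align*}
Let $dz$ be the uniform probability measure on the unit sphere of $\bC^{n+1}$.
By Schur's lemma, $\int\lan\cdot,e_z\ran e_z\,dz$ is the identity divided by
$\dim H_D$. Therefore
\begin{equation}\label{eq: trace}
r_D(\lambda)=\dim H_D\int\bigl(1-\kappa_{D,\lambda}(z)\bigr)\,dz.
\end{equation}
If $h$ is admissible in the definition of $\kappa_{D,\lambda}$, then
\eqref{eq: bomb} gives
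\[
\|h^k\|^2+\lambda^k\sum_{y\in E}|h(y)|^{2k}
\leq\Bigl(\|h\|^2+\lambda\sum_{y\in E}|h(y)|^2\Bigr)^k\leq1.
\]
Hence $\kappa_{kD,\lambda^k}\geq\kappa_{D,\lambda}^k$, and so
$1-\kappa_{kD,\lambda^k}\leq k(1-\kappa_{D,\lambda})$. The lemma follows from
\eqref{eq: trace}, because $\dim H_{kD}\leq k^n\dim H_D$.
\end{proof}

\subsection{A quantitative nondegeneracy result}
From now on $D:=\lfloor d/3\rfloor$.

\begin{proposition}\label{prop: thin}
There is $c_0=c_0(n)>0$ such that every set $E$ of $s$-regular zeros has a
$(D,\lambda_s)$-interpolating subset with at least $c_0|E|$ elements, where
$\lambda_s:=Ce^{s/(24n)}$.
\end{proposition}

\begin{proof}
Let $k:=48n(n+1)$, so that $kD\geq8nd$. Lemmas \ref{lem: bez} and
\ref{lem: rank}(i) give $r_{kD}(2\Lambda_s)\geq|E|/2$. Set
$\mu:=(2\Lambda_s)^{1/k}$, which is a constant multiple of $e^{s/(24n)}$. By
Lemma \ref{lem: power},
\[
r_D(\mu)\geq\frac{|E|}{2k^{n+1}}.
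\]
Lemma \ref{lem: rank}(iii) with $\lambda=4k^{n+1}\mu$ yields the claim, with
$c_0=1/(4k^{n+1})$.
\end{proof}

\begin{corollary}\label{cor: count}
{\rm(i)} A ball of radius $1$ contains at most $Ce^{s/24}$ zeros that are
$s$-regular.

\noindent{\rm(ii)} In the models {\rm(a)}, {\rm(b)} the total number of
$s$-regular zeros is at most $Cs^{n/2}V$.
\end{corollary}

\begin{proof}
(i) Distinct points $y,y'$ of a $(D,\lambda)$-interpolating set satisfy
$1-|\lan y,y'\ran|^{2D}\geq1/\lambda$, so $\dist(y,y')\geq c\lambda^{-1/2}$. A
unit ball thus contains at most $C\lambda^{\beta n/2}$ of them. Apply
Proposition \ref{prop: thin} to the $s$-regular zeros in the ball.

(ii) Let $E$ be the set of $s$-regular zeros. Use the expansion
\eqref{eq: harm} to write $G_{8nd}=G'+G''$, where $G'$ collects the spherical
harmonics of degree at most $m$. Then $\rank G'\leq Cm^n$, and
$\tr G''\leq C|E|e^{-cm^2/d}$ by \eqref{eq: harmtail}. Take $m=C\sqrt{sd}$, with
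$C$ so large that $2\Lambda_s\tr G''\leq|E|/4$. Lemmas \ref{lem: bez} and
\ref{lem: rank}(i),(ii) then give $|E|/2\leq Cm^n+|E|/4$.
\end{proof}

\section{The number of irregular zeros}\label{s: irr}

Denote by $N^*(s)$ the number of zeros that are not $s$-regular. Among the
$2s$-regular zeros, let $N'(s)$ be the number of those with $J(y)<e^{-s}$, and
let $N''(s)$ be the number of those with $|F|_y>e^s$. Almost surely every zero
is $2^js$-regular for large $j$, so
\begin{equation}\label{eq: split}
N^*(s)\leq\sum_{j\geq0}\bigl(N'(2^js)+N''(2^js)\bigr).
\end{equation}

\subsection{Zeros with small Jacobian}

\begin{lemma}\label{lem: small}
For every $s\geq1$ we have
$\E\exp\bigl(\tfrac14c_0sN'(s)\bigr)\leq\exp\bigl(CVe^{-s/4}\bigr)$.
\end{lemma}

\begin{proof}
Set $\lambda:=\lambda_{2s}$, so that $\lambda^n\leq Ce^{s/12}$. Let $S$ be a
deterministic $(D,\lambda)$-interpolating set with $M$ elements. Fix $y\in S$,
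coordinates adapted to $y$, and the corresponding form $h\in H_D$. For
$v\in\bK^n$ define
\[
g_v:=x_0^{d-2D}h^2\,v\ \ \text{in (a), (c)},\qquad
g_v:=\sqrt d\,\lan x',v\ran\,x_0^{d-2D-1}h^2\ \ \text{in (b)}.
\]
Since $\|x_jx_0^m\|^2=1/(m+1)$ and $d-2D\geq d/3$, we have
$\|g_v\|\leq C\lambda|v|$. If $F$ is replaced by $g_v$, then $\Phi$ equals $v$ at
$y$ and vanishes on $S\setminus\{y\}$.

Conditioned on $\Phi=0$ on $S\setminus\{y\}$, the vector $F$ is a standard
Gaussian vector in a subspace that contains all the $g_v$. The conditional
covariance of $\Phi(y)$ is therefore at least $(C\lambda)^{-2}$ times the
identity. Conditioning on fewer points can only increase it. By successive
conditioning, the density of $(\Phi(y))_{y\in S}$ at the origin is at most
$(C\lambda)^{\beta nM}$.

Let $X_M$ be the number of $(D,\lambda)$-interpolating sets that consist of $M$
zeros with $J<e^{-s}$, and let $X_0=1$. By \eqref{eq: KR},
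\[
\E X_M\leq\frac{\bigl(CV(\lambda^ne^{-s})^\beta\bigr)^M}{M!}
\leq\frac{\bigl(CVe^{-s/2}\bigr)^M}{M!}.
\]
Proposition \ref{prop: thin} shows that $X_M\geq1$ for some $M\geq c_0N'(s)$.
Hence
\[
\exp\bigl(\tfrac14c_0sN'(s)\bigr)\leq\sum_{M\geq0}e^{sM/4}X_M,
\]
and it remains to take expectations.
\end{proof}

\subsection{The exponential moment estimate}

\begin{proposition}\label{prop: main}
In all three models, and for every $s\geq1$,
\[
\E\exp\bigl(csN^*(s)\bigr)\leq\exp\bigl(CVe^{-s/4}\bigr).
\]
\end{proposition}

\begin{proof}
H\"older's inequality with the weights $2^{-j-1}$, combined with Lemma
\ref{lem: small}, gives
\begin{align*}
\E\exp\Bigl(\tfrac18c_0s\sum_{j\geq0}N'(2^js)\Bigr)
&\leq\prod_{j\geq0}\Bigl(\E\exp\bigl(\tfrac14c_02^jsN'(2^js)\bigr)\Bigr)^{2^{-j-1}}\\
&\leq\exp\bigl(CVe^{-s/4}\bigr).
\end{align*}
Let $\mathcal O$ and $\mathcal E$ be as in Lemma \ref{lem: energy}. At most
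$e^{-2s}\mathcal E$ of the balls $B(o,1)$, $o\in\mathcal O$, contain a point $y$
with $|F|_y>e^s$. Corollary \ref{cor: count}(i) then gives
$N''(s)\leq Ce^{-s}\mathcal E$. Consequently
\[
s\sum_{j\geq0}N''(2^js)\leq Ce^{-s/4}\mathcal E.
\]
The proposition now follows from \eqref{eq: split}, Lemma \ref{lem: energy} and
the Cauchy--Schwarz inequality.
\end{proof}

\section{The proofs of the main theorems}\label{s: proofs}

\subsection{Proof of Theorem \ref{th: tail}}
Let $t\geq CV$. By Corollary \ref{cor: count}(ii) we can choose
$s=c(t/V)^{2/n}\geq1$ so that at most $t/2$ zeros are $s$-regular. Proposition
\ref{prop: main} gives
\[
\Prob(N_d\geq t)\leq\Prob\bigl(N^*(s)\geq t/2\bigr)\leq\exp(-cst+CV).
\]
Since $V^{2/n}=d$, this proves \eqref{eq: up}.

To prove \eqref{eq: low}, let $m\equiv d\pmod2$ satisfy $\sqrt d\leq m\leq d/2$,
and set $K:=m/\sqrt d$. Let $T_m$ be the Chebyshev polynomial. On $S^n$ consider
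\[
h:=\bigl(T_m(x_1),\dots,T_m(x_n)\bigr)\ \ \text{in (a)},\qquad
h:=\sum_{j=1}^nT_m(x_j)\ \ \text{in (b)}.
\]
By parity, these functions are restrictions of forms of degree $d$. They are
bounded and involve only harmonics of degree at most $m$, so
$\|h\|^2\leq Ve^{CK^2}$ by \eqref{eq: coef}. Choose $\ve=e^{-CK^2}$ such that
$\|\ve h\|^2\leq V$.

Consider the region $x_0>0$, $|x'|\leq1/2$, with $x'$ as coordinates. There the
map $\Phi$ associated with $h$ has a grid of at least $cm^n$ zeros, at mutual
distances at least $c/K$. Its $C^2$ norm is at most $CK^3$, and at these zeros
the inverse of its derivative is bounded by $C$. By the inverse function
theorem, each of these zeros survives every perturbation of $h$ whose $C^2$ norm
on the unit ball around it is at most $cK^{-C}$. Distinct zeros remain distinct.

Let $\mathcal O$ be as in Lemma \ref{lem: energy}, let $\delta:=c\ve K^{-C}$, and
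set
\[
\mathcal A:=\Bigl\{g:\ \sum_{o\in\mathcal O}\|g\|^2_{C^2(B(o,2))}\leq\delta^2V\Bigr\}.
\]
A unit ball contains at most $CK^n$ points of the grid, and $m^n=K^nV$. So, if
the constant in $\delta$ is small enough, at least half of the grid survives in
$\ve h+g$ for every $g\in\mathcal A$. Since $\mathcal A$ is symmetric, the
Cameron--Martin formula gives
\[
\Prob(N_d\geq cm^n)\geq\Prob(F\in\ve h+\mathcal A)\geq e^{-V/2}\,\Prob(F\in\mathcal A).
\]
Write each component of $F$ as $\sum\sqrt{a_{d,l}}\,\xi_{l,i}Y_{l,i}$, with
independent standard Gaussian coefficients, according to \eqref{eq: harm}. By
Sobolev's inequality, its contribution to the sum defining $\mathcal A$ is at
most
\[
CV\sum_{l,i}(1+l^2/d)^{n+3}a_{d,l}\,\xi_{l,i}^2.
\]
By \eqref{eq: harmtail} and Markov's inequality, the terms with $l>Cm$
contribute at most $\delta^2V/2$ in total, with probability at least $1/2$. The
other terms involve at most $Cm^n$ coefficients. They contribute at most
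$\delta^2V/2$ if all these coefficients are bounded by $c\delta$. Thus
\[
\Prob(F\in\mathcal A)\geq\tfrac12(c\delta)^{Cm^n}\geq\exp\bigl(-Cm^{n+2}/d\bigr).
\]
Taking for $m$ a suitable multiple of $t^{1/n}$ proves \eqref{eq: low}.

The bounds on $I$ follow from \eqref{eq: up}, \eqref{eq: low} and Theorem
\ref{th: ldp}, since a convex $I$ is nondecreasing on $[\nu,\infty)$. The proof
of Theorem \ref{th: ldp} below does not use these bounds on $I$. \qed

\subsection{Approximation by independent blocks}\label{ss: blocks}
In this subsection $\bK=\bR$. Fix $s\geq1$ and a large integer $R$, and let $d$
be large in terms of $R$. Set $Q:=[-R-2,R+2]^n$. A point $o\in S^n$ and an
orthonormal frame of $o^\perp$ define a chart
\[
Q\ni x\mapsto\frac{o+x/\sqrt d}{|o+x/\sqrt d|}.
\]
The metric in this chart converges smoothly to the Euclidean one as
$d\to\infty$. We choose such charts $p_1,\dots,p_m$ with the following
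properties.
\begin{itemize}
\item The sets $p_a(Q)$ are at mutual distances at least $\sqrt R$ in $\bP$.
\item The complement of $\bigcup_ap_a([-R,R]^n)$ in $\bP$ is covered by
$CR^{-1/2}V$ unit balls.
\item The ratio $m/V$ has a positive limit as $d\to\infty$.
\end{itemize}
To do so, cover all but a fraction $1/R$ of $\bP$ by finitely many disjoint
closed coordinate cubes, independent of $d$, on which the metric is Euclidean up
to a factor $1+R^{-2}$. In each cube place the centers on a lattice of rescaled
mesh $2R+4\sqrt R$, and orthonormalize the coordinate frame. We set
$g_a:=F\circ p_a$.

\medskip\noindent\emph{A truncated count.}
Let $\theta(x):=\prod_i(1-|x_i|)_+$, so that $\sum_{j\in\bZ^n}\theta(x-j)=1$.
Let $\chi:[0,\infty]\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1/2]$ and to $1$
on $[1,\infty]$. Put $\ve:=ce^{-s}$ and $Q_j:=j+[-2,2]^n$. For a function $g$ on
$Q$, let $u:=g$ in model (a) and $u:=\nabla g$ in model (b), and define
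\[
\Psi(g):=\sum_{j\in\bZ^n\cap[-R,R]^n}\chi\Bigl(\frac1{\ve\|u\|_{C^2(Q_j)}}\Bigr)
\sum_{u(x)=0}\theta(x-j)\,\chi\Bigl(\frac{|\det\nabla u(x)|}\ve\Bigr).
\]
The zeros that contribute to the $j$-th term are $c_s$-separated, so this term is
bounded by $C_s$. Along a segment $u+\tau v$ they move with speed at most
$C_s\|v\|_{C^2(Q_j)}$, by the implicit function theorem. Hence the $j$-th term is
a $C_s$-Lipschitz function of $u\in C^2(Q_j)$.

Let $\mathcal K$ be the Sobolev space $W^{n+4,2}(Q)$. Sobolev's inequality on
each $Q_j$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq: lip}
\Bigl|\sum_{a=1}^m\bigl(\Psi(g_a)-\Psi(\tilde g_a)\bigr)\Bigr|^2
\leq C_sV\sum_{a=1}^m\|g_a-\tilde g_a\|^2_{\mathcal K}
\end{equation}
for arbitrary $\tilde g_a\in\mathcal K$, with $C_s$ independent of $R$.

Every zero is counted in $\sum_a\Psi(g_a)$ with a weight in $[0,1]$. By
\eqref{eq: growth}, the weight is $1$ for the $s$-regular zeros in
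$\bigcup_ap_a([-R,R]^n)$, provided that the constant in $\ve$ is small.
Corollary \ref{cor: count}(i) thus gives
\begin{equation}\label{eq: trunc}
0\leq N_d-\sum_a\Psi(g_a)\leq N^*(s)+C_sR^{-1/2}V.
\end{equation}

\medskip\noindent\emph{A coupling.}
Let $\gamma_1,\dots,\gamma_m$ be independent Gaussian fields on $Q$. Each has as
many components as $F$, and these are independent with covariance
$e^{-|x-x'|^2/2}$. Let $A$ and $B$ be the covariance operators of $(g_a)$ and
$(\gamma_a)$ on $\mathcal K^m$.

The blocks of $A$ have the kernels $\lan p_a(x),p_b(x')\ran^d$. For $a=b$ this
kernel does not depend on $a$, and it converges to $e^{-|x-x'|^2/2}$ in
$C^\infty(Q\times Q)$. For $a\neq b$, its derivatives of any fixed order are
bounded by a constant times $\exp(-c\dist(p_a(x),p_b(x'))^2)$. The trace norm of
a block is at most $CR^C$ times the $C^r$ norm of its kernel, for some $r=r(n)$.
So, for large $d$, the trace norms of the blocks in any row of $A-B$ add up to at
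most $\eta_R:=CR^Ce^{-cR}$. Hence
\[
\|A-B\|\leq\eta_R,\qquad\tr|A-B|\leq m\eta_R.
\]

We realize the two Gaussian vectors as $A^{1/2}\xi$ and $B^{1/2}\xi$, with the
same white noise $\xi$. This is the coupling used in \cite[App.~A]{N}, where it
is credited to G.~Lowther. The difference has covariance
$\Sigma=(A^{1/2}-B^{1/2})^2$. Operator monotonicity of the square root gives
$\|\Sigma\|\leq\|A-B\|$. The Powers--St{\o}rmer inequality \cite{PS} gives
$\tr\Sigma\leq\tr|A-B|$. By \eqref{eq: chi},
\begin{equation}\label{eq: couple}
\E\exp\Bigl(\frac1{4\eta_R}\sum_a\|g_a-\gamma_a\|^2_{\mathcal K}\Bigr)\leq e^{m/2}\leq e^{CV}.
\end{equation}

\subsection{Proof of Theorem \ref{th: ldp}}
For each integer $s\geq1$ choose $R=R(s)$ so large that the constants in
\eqref{eq: trunc} and \eqref{eq: lip} satisfy $C_sR^{-1/2}\leq1/s$ and
$C_s\eta_R\leq1/s$. Set
\[
Y_{d,s}:=V^{-1}\sum_{a=1}^m\Psi(\gamma_a).
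\]
Let $0<\delta<1$ and $s\geq3/\delta$. Combining \eqref{eq: lip},
\eqref{eq: trunc}, \eqref{eq: couple} and Proposition \ref{prop: main}, we obtain
\begin{equation}\label{eq: good}
\limsup_{d\to\infty}V^{-1}\log\Prob\bigl(|V^{-1}N_d-Y_{d,s}|>\delta\bigr)\leq C-c\delta^2s.
\end{equation}
The right-hand side tends to $-\infty$ as $s\to\infty$. In other words, the
$Y_{d,s}$ are exponentially good approximations of $V^{-1}N_d$.

The variables $\Psi(\gamma_a)$ are bounded, independent and identically
distributed, and their law does not depend on $d$. By Cram\'er's theorem,
$Y_{d,s}$ satisfies a large deviation principle with speed $V$. Its rate
function $I_s$ is convex and has a single zero $\nu_s$. By
\cite[Thm.~4.2.16(a)]{DZ}, the sequence $V^{-1}N_d$ then satisfies the weak large
deviation principle with rate function
\[
I(x)=\sup_{\delta>0}\,\liminf_{s\to\infty}\,\inf_{|x'-x|<\delta}I_s(x').
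\]
The estimate \eqref{eq: up} gives exponential tightness. So the full principle
holds and $I$ has compact sublevel sets \cite[Lemma~1.2.18]{DZ}. The same
argument applies along any subsequence of values of $s$. We may choose one along
which $I_s$ has a $\Gamma$-limit. This limit equals $I$, which is therefore
convex.

Given $\delta$, choose $s$ such that the right-hand side of \eqref{eq: good} is
negative. Then $\Prob(|V^{-1}N_d-\nu_s|>2\delta)$ is exponentially small in $V$,
so all the zeros of $I$ lie within $2\delta$ of $\nu_s$. Since $\delta$ is
arbitrary, $I$ has exactly one zero $\nu$, and $V^{-1}N_d\to\nu$ in probability.
By \eqref{eq: up} the sequence is uniformly integrable, so
$V^{-1}\E N_d\to\nu$. \qed

\subsection{Proof of Theorem \ref{th: complex}}
Here $V=d^n$. Let $s\geq C\log d$ and $\ve:=e^{-(2n+5)s}$. Fix a system $F$ with
$d^n$ simple zeros and $\|F\|\leq e^s$. Let $G=(g_1,\dots,g_n)$ be a Kostlan
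system, and denote by $\E_G$ the expectation with respect to it.

We first show that the zeros of $F+\ve G$ are equidistributed on average. For a
unit vector $z$, the variable $g_j(z)$ is a standard complex Gaussian. By
subharmonicity of $\log|\cdot|$ and by Jensen's inequality,
\[
\log\ve-C\leq u_j(z):=\E_G\log|f_j(z)+\ve g_j(z)|\leq s+1.
\]
Thus $|u_j|\leq Cs$. Let $W_j$ be the variety defined by the first $j$
components of $F+\ve G$, with $W_0=\bC\bP^n$. Almost surely it is smooth, of
codimension $j$ and degree $d^j$. We apply the Poincar\'e--Lelong formula on
$W_{j-1}$ and average over $g_j$. For a $C^2$ function $\psi$ this gives
\[
\E_{g_j}\int_{W_j}\psi\,\omega^{n-j}-d\int_{W_{j-1}}\psi\,\omega^{n-j+1}
=\int_{W_{j-1}}u_j\,\tfrac i\pi\partial\bar\partial\psi\wedge\omega^{n-j}.
\]
The right-hand side is bounded in absolute value by $Csd^{j-1}\|\psi\|_{C^2}$.
Dividing by $d^j$ and summing over $j$, we obtain
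\begin{equation}\label{eq: mean}
\Bigl|\E_GZ_{F+\ve G}(\psi)-\int\psi\,\omega^n\Bigr|\leq\frac{Cs}d\,\|\psi\|_{C^2}.
\end{equation}

Now let $y$ be an $s$-regular zero of $F$. By \eqref{eq: growth}, the map
$z\mapsto F(1,z/\sqrt d)$ has $C^2$ norm at most $Ce^s$ on the unit ball. The
inverse of its derivative at $0$ therefore has norm at most $Ce^{ns}$. It follows
that
\[
|F(1,z/\sqrt d)|\geq ce^{-ns}|z|\quad\text{for }|z|\leq ce^{-(n+1)s}.
\]
If $\|G\|\leq e^s$, Rouch\'e's theorem gives a zero of $F+\ve G$ in the ball
$|z|<e^{-(n+2)s}$. These balls are disjoint for distinct $s$-regular zeros. The
event $\|G\|>e^s$ has probability at most $e^{-s}$. Hence, if $\psi\geq0$ and
$\|\psi\|_{C^2}\leq2$, then \eqref{eq: mean} gives
\[
Z_F(\psi)\leq\int\psi\,\omega^n+C\Bigl(\frac sd+e^{-s}+\frac{N^*(s)}{d^n}\Bigr).
\]
Since $Z_F(1)=1$, the choices $\psi=1\pm\varphi$ yield
\[
\Bigl|Z_F(\varphi)-\int\varphi\,\omega^n\Bigr|\leq C\Bigl(\frac sd+\frac{N^*(s)}{d^n}\Bigr).
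\]

Take $s=c\delta d$, and let $F$ be random again. The event in
\eqref{eq: complex} forces $\|F\|>e^s$ or $N^*(s)\geq c\delta d^n$. By
\eqref{eq: chi}, the first alternative has probability at most
$\exp(Cd^n-e^{2s}/4)\leq\exp(-d^{n+1})$. By Proposition \ref{prop: main}, the
second has probability at most $C\exp(-c\delta^2d^{n+1})$. This proves
\eqref{eq: complex}.

The upper bound for the hole probability follows by taking a nonzero
$\varphi\geq0$ supported in $U$. For the lower bound we argue as in \cite{SZZ}.
Choose coordinates such that $|x_0|\geq b>0$ on the unit vectors representing
points of $U$. If $\|f_1-x_0^d\|<b^d$, then $f_1$ has no zero in $U$. Since
$\dim H_d\leq Cd^n$, this event has probability at least $\exp(-C_Ud^{n+1})$.
\qed

\appendix

\section{Auxiliary estimates}\label{s: a}

Let $X$ be a centered Gaussian vector in a Hilbert space, with covariance
$\Sigma$. Diagonalizing $\Sigma$ shows that
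\begin{equation}\label{eq: chi}
\E\exp\bigl(\tau\|X\|^2\bigr)\leq\exp(2\tau\tr\Sigma),\qquad
0\leq\tau\leq\frac1{4\|\Sigma\|}.
\end{equation}

\begin{lemma}\label{lem: energy}
Let $\mathcal O$ be a maximal $1$-separated subset of $\bP$, and set
\[
\mathcal E:=\sum_{o\in\mathcal O}\ \sup_{y\in B(o,1)}|F|_y^2.
\]
Then $\E e^{\tau\mathcal E}\leq e^{C\tau V}$ for $0\leq\tau\leq c$.
\end{lemma}

\begin{proof}
In coordinates adapted to $o$, let $A_o(x_0,x'):=(x_0,\frac34x')$. The operator
$S_oh:=h\circ A_o$ on $H_d$ is self-adjoint. If the lines $y$ and $o$ make the
angle $\vartheta$, then
\[
|\lan x,y\ran|^2\leq(|x_0|+\vartheta|x'|)^2
\leq(1+10\vartheta^2)|x_0|^2+\bigl(\vartheta^2+\tfrac1{10}\bigr)|x'|^2.
\]
Hence
\[
|B_yx|^2=\tfrac14|x|^2+\tfrac34|\lan x,y\ran|^2\leq(1+10\vartheta^2)|A_ox|^2.
\]
This bounds the norm of $B_yA_o^{-1}$ and of its adjoint $A_o^{-1}B_y$. For
$y\in B(o,1)$ we have $\vartheta^2\leq1/d$, so \eqref{eq: bomb} gives
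$|F|_y\leq C\|S_oF\|$. Thus $\mathcal E\leq C\|X\|^2$, where
$X:=(S_oF)_{o\in\mathcal O}$.

The covariance of $X$ has trace at most
\[
C|\mathcal O|\sum_l(l+1)^{n-1}(9/16)^l\leq CV,
\]
and its blocks are the operators $S_oS_{o'}$. Let $\vartheta$ now be the angle
between the lines $o$ and $o'$. For a nonzero vector $x$, either $x$ makes an
angle at least $\vartheta/2$ with $o'$, or $A_{o'}x$ makes such an angle with
$o$. In both cases $|A_oA_{o'}x|\leq(1-c\vartheta^2)|x|$. By \eqref{eq: bomb},
\[
\|S_oS_{o'}\|\leq\exp\bigl(-c\dist(o,o')^2\bigr).
\]
Schur's test shows that the covariance of $X$ has norm at most $C$, and
\eqref{eq: chi} completes the proof.
\end{proof}

Finally, let $Y_{l,i}$ be the spherical harmonics of degree $l$, orthonormal for
the uniform probability measure on $S^n$. There are at most $C(l+1)^{n-1}$ of
them. For every integer $N\geq1$, the Funk--Hecke formula gives
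\begin{equation}\label{eq: harm}
\begin{gathered}
\lan p,q\ran^N=\sum_{\substack{l\leq N\\ l\equiv N\ (2)}}a_{N,l}\sum_iY_{l,i}(p)Y_{l,i}(q),\\
a_{N,l}=\frac{N!\,\Gamma(\frac{n+1}2)}{2^N\,(\frac{N-l}2)!\;\Gamma(\frac{N+l+n+1}2)}.
\end{gathered}
\end{equation}
In particular, the functions $\sqrt{a_{N,l}}\,Y_{l,i}$ form an orthonormal basis
of $H_N$. By Stirling's formula the first coefficient is of order $N^{-n/2}$.
Moreover $a_{N,l+2}/a_{N,l}=(N-l)/(N+l+n+1)$. Therefore
\begin{equation}\label{eq: coef}
cN^{-n/2}e^{-Cl^2/N}\leq a_{N,l}\leq CN^{-n/2}e^{-cl^2/N},
\end{equation}
where the lower bound is needed only for $l\leq N/2$. Summing the upper bound, we
obtain for every $m\geq0$
\begin{equation}\label{eq: harmtail}
\sum_{l\geq m}\sum_i(1+l^2/N)^{n+3}a_{N,l}\leq Ce^{-cm^2/N}.
\end{equation}

\end{document}
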